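\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Card}{card}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The fourth Pythagoras number of $\RR(x)$ is four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $n$--th Pythagoras number $p_n(K)$ of a field $K$ is the smallest $\ell$ such that every sum of $n$--th powers in $K$ is a sum of $\ell$ of them. Choi, Lam, Prestel and Reznick \cite{CLPR96} showed that $3\leq p_4(\RR(x))\leq 6$. We prove that $p_4(\RR(x))=4$. More generally, $p_n(R(x))\leq n$ for every even $n$ and every real closed field $R$. For the upper bound we solve the Fermat equation in Laurent polynomials, create long gaps in the exponents by a monomial substitution, and use the coefficients in the gaps to turn an approximate representation into an exact one. For the lower bound we show that a real polynomial of degree $12$ with algebraically independent roots is not a sum of three fourth powers of real rational functions.
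\end{abstract}

\maketitle

\section{Introduction}

Given a commutative ring $A$ and $n\in\NN$, the \textbf{$n$--th Pythagoras number} $p_n(A)$ is the smallest $\ell\in\NN\cup\{\infty\}$ such that every sum of $n$--th powers in $A$ can be written as
$$f_1^n+\cdots+f_\ell^n\qquad (f_i\in A).$$
We study this number for even $n$ and the field $R(x)$ of rational functions in one variable over a real closed field $R$. It is classical that $p_2(R(x))=2$.

Becker \cite{Bec82} characterized the sums of $n$--th powers in a formally real field by valuations and proved that $p_n(R(x))$ is finite. For the first exponent beyond squares, Choi, Lam, Prestel and Reznick \cite{CLPR96} obtained
\begin{equation}\label{old}
3\leq p_4(R(x))\leq 6,
\end{equation}
and Schmid \cite{Sch94} extended the upper bound to function fields of real curves. To our knowledge neither inequality in \eqref{old} has been improved since, and $p_n(\RR(x))$ was not known for any even $n>2$.

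Polynomial rings behave differently. By \cite{Pre84}, a polynomial can be a sum of fourth powers in $\RR(x)$ without being one in $\RR[x]$. Kowalczyk and Vill \cite{KV+} showed that $p_n(\RR[x,y])=\infty$ for all even $n$, and Kowalczyk \cite{Kow+} recently proved that $p_n(\RR[x])=\infty$ for all even $n\geq4$. Over $\CC$, where positivity plays no role, Brosch and Shapiro \cite{BS+} proved that every binary form of degree divisible by $n$ is a sum of $n$ $n$--th powers of forms.

In this article we first prove that
\begin{equation}\label{new1}
p_n(R(x))\leq n\quad\text{for every even $n$ and every real closed field $R$.}
\end{equation}
So the bound valid for complex polynomials holds over the reals once denominators are allowed. Then we prove that $p_n(\RR(x))\geq4$ for every even $n\geq 4$. Together these give
\begin{equation}\label{new2}
p_4(\RR(x))=4.
\end{equation}
We do not determine $p_n(\RR(x))$ for $n\geq6$.

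One step in the proof of \eqref{new1} resembles an idea from Zalar's work on truncated moment problems \cite{Zal22}. There a monomial substitution identifies bivariate polynomials on the curves $xy=1$ and $x^2y=1$ with univariate Laurent polynomials, and an exponent missed by the substitution, a \textbf{gap}, is treated as a free parameter. We use the substitution $y=z^M$ with $M$ large. It turns a fixed solution of the Fermat equation in Laurent polynomials in $y$ into a solution in $z$ with long gaps. Any Laurent polynomial in $z$ can be lifted to a bivariate one, of degree at most $M$ in $z$ and $z^{-1}$, and in the range we need the norm of the lifting does not depend on $M$. The coefficients in the gaps can therefore absorb a perturbation of a fixed size and of arbitrarily large degree. The Weierstrass approximation theorem reduces every sum of $n$--th powers to such a perturbation. To cover non-archimedean fields $R$ we replace $z^M$ by a finite Blaschke product. No theorem of \cite{Zal22} is needed.

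\subsection{Reader's Guide}
Section \ref{S2} fixes notation and states the known results that we use. Section \ref{S3} contains the representation theorem (see Theorem \ref{main}) and the bound \eqref{new1} (see Corollary \ref{upper}). In Section \ref{S4} we show that three summands do not suffice (see Theorem \ref{lower}) and deduce \eqref{new2} (see Corollary \ref{four}).

\section{Preliminaries}\label{S2}

From now on $n=2s\geq4$ is a fixed even integer. For an integer $k\geq0$ let
$$L_k:=\Span_\CC\{w^{-k},w^{-k+2},\ldots,w^{k-2},w^k\}.$$
A Laurent polynomial is \textbf{real} if it takes real values on the unit circle. A polynomial $D\in R[x]$ is \textbf{positive} if $D(x)>0$ for all $x\in R$. The following fact is due to de la Vall\'ee Poussin.

\begin{proposition}\label{VP}
Let $M\in\NN$ and let $F$ be a rational function whose only possible pole in the closed unit disc is a pole of order at most $2M$ at $0$. There is a polynomial $T$ in $z^{-1}$ of degree at most $2M$, depending linearly on $F$, such that $F-T$ has a pole of order at most $M$ at $0$ and
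$$\max_{|z|=1}|T|\leq 3\max_{|z|=1}|F|.$$
\end{proposition}

\begin{proof}
The Fej\'er mean $\sigma_N$ multiplies the $k$--th Fourier coefficient by $\max(1-|k|/N,0)$ and does not increase the maximum norm. The multiplier of $2\sigma_{2M}-\sigma_M$ equals $1$ for $|k|\leq M$ and $0$ for $|k|\geq 2M$. Take $T=z^{-2M}(2\sigma_{2M}-\sigma_M)(z^{2M}F)$.
\end{proof}

A vector bundle on $\PP^1$ is \textbf{ample} if it is a direct sum of line bundles of positive degrees. A smooth rational curve $T$ in a smooth complex variety $X$ is \textbf{very free} if the restriction to $T$ of the tangent bundle $T_X$ is ample. The next theorem is a case of the rational connectedness of Fano varieties, due to Campana and to Koll\'ar, Miyaoka and Mori.

\begin{theorem}[{\cite[Theorems V.2.13 and IV.3.9]{Kol96}}]\label{free}
Let $X\subset\PP^n_\CC$ be a smooth hypersurface of degree $n\geq4$. Every point $a\in X$ lies on a very free smooth rational curve $T\subset X$.
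\end{theorem}

Since $H^1(T_X|_T(-2))=0$, the tangent directions at $a$ of the small deformations of $T$ through $a$ fill an open set. Hence $T$ can be chosen with its tangent at $a$ outside any given hyperplane of the tangent space.

\begin{theorem}[{\cite[Section 2]{GHS03}, \cite[Section I.2]{Kol96}}]\label{nodal}
Let $Y$ be a smooth complex projective variety and $\cC\subset Y$ a nodal curve with smooth components and normal bundle $N_\cC$. Then:
\begin{enumerate}[(1)]
\item For a component $\cC'$, the restriction $N_\cC|_{\cC'}$ is the sheaf of sections of $N_{\cC'}$ that are allowed a simple pole at each node, in the direction of the other branch.
\item If $H^1(N_\cC)=0$, the Hilbert scheme of $Y$ is smooth at $[\cC]$ with tangent space $H^0(N_\cC)$.
\item In this case, near a node $a$ the universal curve has an analytic equation $uv=\phi_a$, where $\phi_a$ is a holomorphic function on the Hilbert scheme near $[\cC]$. Its differential at $[\cC]$ is $\xi\mapsto\lambda_a(\xi(a))$ for a nonzero linear form $\lambda_a$ on the fiber of $N_\cC$ at $a$.
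\end{enumerate}
\end{theorem}

Finally, we need a consequence of the Riemann existence theorem.

\begin{theorem}[{\cite[Section 4.6]{Sza09}}]\label{RET}
Let $K\subseteq C$ be algebraically closed fields of characteristic $0$. If all critical values of a nonconstant $g\in C(x)$ lie in $\PP^1(K)$, then $g=g_0\circ\mu$ with $g_0\in K(x)$ and $\mu$ a M\"obius transformation over $C$.
\end{theorem}

\section{Representations with $n$ summands}\label{S3}

In this section we represent every polynomial that is comparable to the $s$--th power of a positive polynomial (see Theorem \ref{main}). The bound \eqref{new1} follows as a corollary.

\begin{theorem}\label{main}
Let $R$ be a real closed field and $f,D\in R[x]$ with $D$ positive. Assume that for some rational number $c\in(0,1)$,
$$c\,D(x)^s\leq f(x)\leq D(x)^s\qquad(x\in R).$$
Then there are $p_1,\ldots,p_n,q\in R[x]$, with $q$ positive, such that
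$$q^nf=p_1^n+\cdots+p_n^n.$$
Moreover, their degrees are bounded in terms of $n$, $c$ and $\deg D$ only.
\end{theorem}

\begin{remark}
Theorem \ref{main} provides a rational point on the Fano hypersurface $x_1^n+\cdots+x_n^n=fx_0^n$ over $R(x)$. Over $\CC(x)$ such a point exists by Tsen's theorem. For the general question of rational points on rationally connected varieties over function fields of real curves, see Benoist and Wittenberg \cite{BW21}. The technique of attaching very free curves and smoothing, used in Subsection \ref{sub1}, is due to Koll\'ar, Miyaoka and Mori (see \cite[Section II.7]{Kol96}). We follow the variant in \cite{GHS03}. Attaching conjugate curves in order to stay over the ground field goes back to \cite{Kol99}.
\end{remark}

\subsection{A solution of the Fermat equation in Laurent polynomials}\label{sub1}

\begin{proposition}\label{base}
There are an odd integer $\nu\geq3$ and real Laurent polynomials $P_1,\ldots,P_n\in L_\nu$, $Q\in L_{\nu-1}$ such that:
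\begin{enumerate}[(1)]
\item $P_1^n+\cdots+P_n^n=Q^n$, and $Q>0$ on the unit circle.
\item Every element of $L_{n\nu-2}$ is of the form
$$\sum_{i=1}^nP_i^{n-1}H_i-Q^{n-1}H_0,\qquad H_0\in L_{\nu-3},\quad H_1,\ldots,H_n\in L_{\nu-2}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X\subset\PP^n_\CC$ be the smooth hypersurface $x_1^n+\cdots+x_n^n=x_0^n$. Define the vector bundle $E$ by the exact sequence
\begin{equation}\label{defE}
0\to E\to\cO_X(1)^{n+1}\to\cO_X(n)\to0,
\end{equation}
where the last map is given by $(-x_0^{n-1},x_1^{n-1},\ldots,x_n^{n-1})$. By the Euler sequence, the quotient of $E$ by its section $(x_0,\ldots,x_n)$ is $T_X$.

\medskip
\noindent\textbf{Claim 1.} If $T\subset X$ is very free, then $E|_T$ is ample.
\medskip

Parametrize $T$ by a vector $A(u,v)$ of binary forms. The derivatives $\partial_uA$ and $\partial_vA$ define maps $\cO_{\PP^1}(1)\to E|_T$. A homomorphism $E|_T\to\cO_{\PP^1}(k)$ with $k\leq0$ vanishes on both, and by Euler's identity also on $A$. So it factors through the ample bundle $T_X|_T$ and must be zero. This proves Claim 1.
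\medskip

On $Y:=\PP^1\times X$ consider the commuting involutions
\begin{align*}
(w,[x_0:x_1:\cdots:x_n])&\mapsto(-w,[-x_0:x_1:\cdots:x_n]),\\
(w,[x_0:x_1:\cdots:x_n])&\mapsto(1/\bar w,[\bar x_0:\bar x_1:\cdots:\bar x_n]).
\end{align*}
They generate a group $G$ of order $4$. For $\zeta=e^{\pi\sqrt{-1}/(s+1)}$ the binomial theorem gives the classical identity
$$\sum_{j=0}^s(\zeta^jw+\zeta^{-j}w^{-1})^{n}=(s+1)\binom{n}{s}.$$
Take the $s+1$ expressions in parentheses as $x_1,\ldots,x_{s+1}$, the positive $n$--th root of the right-hand side as $x_0$, and the other coordinates equal to $0$. This defines a map $\gamma_0\colon\PP^1\to X$ whose graph $\cC_0\subset Y$ is $G$--invariant.

By a \textbf{comb} we mean the union of $\cC_0$ with finitely many very free curves, the \textbf{teeth}, that lie in distinct fibers $\{w\}\times X$ and meet $\cC_0$. A comb is a connected nodal curve.

\medskip
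\noindent\textbf{Claim 2.} There is a $G$--invariant comb $\cC$, with $\kappa$ teeth, such that
$$H^1\big(N_\cC|_{\cC_0}(-4)\big)=0\quad\text{and}\quad H^1\big((\gamma_0^*E)(\kappa-4)\big)=0.$$

Let $\cC$ be a $G$--invariant comb, e.g., $\cC_0$, and put $\mathcal F=N_\cC|_{\cC_0}(-4)$. By Serre duality, $H^1(\mathcal F)$ is dual to $\Hom(\mathcal F,\cO(-2))$. Suppose the latter contains $\eta\neq0$. Choose $w$ with $0<|w|<1$, over which there is no tooth and at which $\eta$ does not vanish. The fiber of $\mathcal F$ at $w$ is the tangent space of $X$ at $\gamma_0(w)$. By Theorem \ref{free} and the comment after it, there is a very free curve $T\subset\{w\}\times X$ through this point whose tangent is not in the kernel of $\eta$. The four curves in the $G$--orbit of $T$ lie in distinct fibers, and we add them to $\cC$.

By Theorem \ref{nodal}.(1), this replaces $\mathcal F$ by a larger bundle of the same rank, to which $\eta$ does not extend. So $\dim H^1(\mathcal F)$ drops, and after finitely many steps it is $0$. Adding further orbits of teeth keeps it $0$ and makes $\kappa$ as large as we wish. This proves Claim 2.

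\medskip
\noindent\textbf{Claim 3.} There is a map $\gamma\colon\PP^1\to X$ with $G$--invariant graph and $H^1\big((\gamma^*E)(-4)\big)=0$.
\medskip

Let $\cC$ be as in Claim 2 and let $a_T$ be the node on the tooth $T$. For every vector bundle $\mathcal B$ on $\cC$ there is an exact sequence
\begin{equation}\label{comb}
0\to\bigoplus_T\mathcal B|_T(-a_T)\to\mathcal B\to\mathcal B|_{\cC_0}\to0.
\end{equation}
The normal bundle of $T$ in $Y$ is a quotient of $\cO\oplus T_X|_T$, so it is globally generated. By Theorem \ref{nodal}.(1), $H^1(N_\cC|_T(-a_T))=0$. Now \eqref{comb} and Claim 2 show that $H^1(N_\cC)=0$, and that a global section of $N_\cC$ can be prescribed arbitrarily at any four points of $\cC_0$.

Given a node $a$, take a section $\xi$ with $\lambda_a(\xi(a))\neq0$ that vanishes at the other three nodes in the orbit of $a$. The sum of its $G$--translates is invariant and has the same value at $a$. A real vector space is not a finite union of proper subspaces, so there is an invariant section $\xi$ with $\lambda_a(\xi(a))\neq0$ for all nodes $a$.

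The Hilbert scheme is a manifold near $[\cC]$, and $G$ acts on it smoothly with $[\cC]$ fixed. A smooth action of a finite group is linear in suitable coordinates around a fixed point. Hence there is a smooth arc $t\mapsto[\cC^t]$ of $G$--invariant curves, starting at $[\cC]$ with tangent vector $\xi$. By Theorem \ref{nodal}.(3), $\cC^t$ is smooth for small $t\neq0$. It is connected and has intersection number $1$ with the fibers $\{w\}\times X$, so it is the graph of a map $\gamma\colon\PP^1\to X$.

Choose a smooth point of $\cC$ on each component and extend these points to local holomorphic sections $\tau_0$ (for $\cC_0$) and $\tau_T$ of the universal curve. The line bundle
$$\Lambda=\cO\Big((\kappa-4)\tau_0-\sum_T\tau_T\Big)$$
has degree $-4$ on $\cC^t$. By Claim 1, $H^1(E|_T(-2))=0$ for every tooth. So \eqref{comb} and Claim 2 give $H^1(\cC,E\otimes\Lambda)=0$, where $E$ is pulled back to $Y$. By semicontinuity the same holds on $\cC^t$ for small $t$. This proves Claim 3.
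\medskip

It remains to write $\gamma$ in coordinates. The unit circle is mapped to real points of $X$, where $x_0\neq0$. The points $\gamma(0)$ and $\gamma(\infty)$ are fixed by $x_0\mapsto-x_0$, so they satisfy $x_0=0$. Thus the pullback of the hyperplane $x_0=0$ consists of $0$ and $\infty$, with the same multiplicity $k\geq1$, and of $l\geq0$ orbits $\{\pm c_j,\pm1/\bar c_j\}$ with $0<|c_j|<1$, repeated according to multiplicity. So $\gamma$ has degree $2\nu$, where $\nu=k+2l$. Put
$$Q(w)=\prod_{j=1}^l(w^2-c_j^2)(w^{-2}-\bar c_j^{\,2}),\qquad P_i=Q\cdot\Big(\frac{x_i}{x_0}\circ\gamma\Big).$$
Then $Q>0$ on the unit circle, and $w^\nu(Q,P_1,\ldots,P_n)$ are the sections of $\cO(2\nu)$ defining $\gamma$. By $G$--invariance the $P_i$ are real and odd Laurent polynomials. One of them has a pole of order exactly $\nu$ at $0$, so $\nu$ is odd. Hence $P_i\in L_\nu$ and $Q\in L_{2l}\subseteq L_{\nu-1}$, and (1) holds.

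Pull back \eqref{defE} by $\gamma$ and twist by $\cO(-4)$. By Claim 3, the map
$$H^0(\cO(2\nu-4))^{n+1}\to H^0(\cO(2n\nu-4))$$
is surjective. In particular $\nu\neq1$, so $\nu\geq3$. Dividing by $w^{n\nu-2}$, we obtain the representations in (2) with Laurent polynomials $H_i$ whose exponents lie in $[-\nu+2,\nu-2]$. The elements of $L_{n\nu-2}$ and $Q^{n-1}$ are even, while the $P_i^{n-1}$ are odd. So we may replace $H_0$ by its even part and $H_1,\ldots,H_n$ by their odd parts. This gives (2).
\end{proof}

We fix $\nu$, $Q$ and $P_1,\ldots,P_n$ for the rest of the section.

\subsection{Filling the gaps}\label{sub2}

Let $D\in\RR[x]$ be positive of degree $2e>0$. Write $D=|h|^2$ on $\RR$, where $h$ is a positive multiple of $\prod_{j=1}^m(x-a_j)^{M_j}$ and $a_1,\ldots,a_m$ are the distinct roots of $D$ in the upper half-plane. Put
$$b_j(x)=\frac{x-a_j}{x-\bar a_j},\qquad\theta=\prod_{j=1}^mb_j^{M_j},\qquad\omega=\frac{h}{|h|}.$$
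On $\RR$ these functions have modulus $1$, and $\omega^2=\theta$. For $k\geq0$ consider the space of functions on $\RR$
$$V_k:=\big\{p/|h|^k\colon p\in\CC[x],\ \deg p\leq ke\big\}$$
with the supremum norm. It is closed under complex conjugation, and we write $V_k^\RR$ for its real-valued elements. We have $V_kV_l\subseteq V_{k+l}$, $V_k\subseteq V_{k+2}$ and $\omega^{\pm1}\in V_1$. So $P(\omega)\in V_k$ for every $P\in L_k$.

If $m=1$, then $V_{2K}$ is the space of Laurent polynomials in $z=b_1$ with exponents in $[-KM_1,KM_1]$, and $\theta=z^{M_1}$. In this case the next proposition is the lifting from the curve $y=z^{M_1}$ described in the introduction. The point is that its bound does not involve the multiplicities $M_j$.

\begin{proposition}\label{split}
Let $K\geq2$. Every $g\in V_{2K}$ can be written as
$$g=\sum_{k=-K+1}^{K-1}\theta^kg_k,\qquad g_k\in V_2,\quad\|g_k\|\leq4^{2Km}\|g\|,$$
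where the $g_k$ depend linearly on $g$.
\end{proposition}

\begin{proof}
For integers $\alpha,\beta\geq0$ let $W(\alpha,\beta)$ be the space of rational functions that have poles of order at most $\alpha M_j$ at $a_j$ and at most $\beta M_j$ at $\bar a_j$, and no other poles on the Riemann sphere. Then $V_{2K}=W(K,K)$ and $\theta\,W(\alpha+1,\beta)=W(\alpha,\beta+1)$.

\medskip
\noindent\textbf{Claim.} Let $\beta\geq1$. Every $g\in W(2,\beta)$ can be written as $g=g'+\theta g''$, where $g'\in W(2,0)$ and $g''\in W(2,\beta-1)$ depend linearly on $g$ and have norms at most $4^m\|g\|$.
\medskip

We lower the poles at $a_1,\ldots,a_m$ one at a time. Put $r_0=g$. Assume that $r_{j-1}\in W(2,\beta)$ has poles of order at most $M_l$ at $a_l$ for all $l<j$, and let
$$\Theta=\prod_{l<j}b_l^{M_l}\prod_{l>j}b_l^{2M_l}.$$
The only possible pole of $\Theta r_{j-1}$ in the closed upper half-plane is $a_j$. So Proposition \ref{VP} applies to this function in the variable $z=b_j$, with $M=M_j$. Let $T$ be the resulting polynomial in $b_j^{-1}$ and put $r_j=r_{j-1}-T/\Theta$.

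The function $T/\Theta$ lies in $W(2,0)$, has poles of order at most $M_l$ at $a_l$ for $l<j$, and has norm at most $3\|r_{j-1}\|$. Since $\Theta(a_j)\neq0$, the function $r_j\in W(2,\beta)$ has poles of order at most $M_l$ at $a_l$ for all $l\leq j$, and $\|r_j\|\leq4\|r_{j-1}\|$. Thus $r_m\in W(1,\beta)$, and the Claim holds with $g'=g-r_m$ and $g''=r_m/\theta$.
\medskip

Now let $g\in V_{2K}$. Then $\theta^{K-2}g\in W(2,2K-2)$. Applying the Claim $2K-2$ times gives $\theta^{K-2}g=\sum_{l=0}^{2K-2}\theta^lg_l'$ with $g_l'\in W(2,0)$ and $\|g'_l\|\leq4^{2Km}\|g\|$. Take $g_{l-K+1}=\theta g_l'\in W(1,1)=V_2$.
\end{proof}

\begin{proposition}\label{near}
For every $m\in\NN$ there is $\varepsilon=\varepsilon(n,m)>0$ with the following property. Let $D\in\RR[x]$ be positive of any degree $2e>0$, with at most $m$ distinct roots in the upper half-plane. If $F\in\RR[x]$ satisfies
$$|F-D^s|\leq\varepsilon D^s\quad\text{on }\RR,$$
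then $q^nF=p_1^n+\cdots+p_n^n$ for some $p_1,\ldots,p_n,q\in\RR[x]$ of degrees at most $\nu e$, with $q$ positive.
\end{proposition}

\begin{proof}
Below, $c_1$ and $c_2$ are constants that depend only on $n$ and $m$. Equip $Z=V_{\nu-1}^\RR\times(V_\nu^\RR)^n$ with the maximum of the norms and define
$$\Phi\colon Z\to V_{n\nu}^\RR,\qquad\Phi(y_0,y_1,\ldots,y_n)=y_1^n+\cdots+y_n^n-y_0^n.$$
The point $y^*=(Q(\omega),P_1(\omega),\ldots,P_n(\omega))\in Z$ satisfies $\Phi(y^*)=0$. Since $|\omega|=1$, its norm is bounded independently of $D$.

By Proposition \ref{base}.(2), for $|k|\leq s\nu-1$ we can fix $H_{k,0}\in L_{\nu-3}$ and $H_{k,1},\ldots,H_{k,n}\in L_{\nu-2}$, independent of $D$, such that
$$n\sum_{i=1}^nP_i^{n-1}H_{k,i}-nQ^{n-1}H_{k,0}=w^{2k}.$$
Decompose $g\in V_{n\nu}^\RR$ by Proposition \ref{split} with $K=s\nu$, and put
$$Jg=\operatorname{Re}\sum_kg_k\cdot\big(H_{k,0}(\omega),H_{k,1}(\omega),\ldots,H_{k,n}(\omega)\big).$$
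Since $g_k\in V_2$, we have $Jg\in Z$. Since $\omega^{2k}=\theta^k$ and $y^*$ is real-valued, $J$ is a linear right inverse of the derivative $\Phi'(y^*)$. Moreover, $\|J\|\leq c_1$.

The function $u=F/D^s$ is bounded, so $u-1\in V_n^\RR$, and $\|u-1\|\leq\varepsilon$. Writing $y=y^*+Jg$, define
$$\Psi(g)=g-\Phi(y)+(u-1)y_0^n.$$
As $y_0\in V_{\nu-1}$, the last term lies in $V_{n\nu}$. So $\Psi$ maps $V_{n\nu}^\RR$ to itself. The derivative of $g\mapsto g-\Phi(y)$ is $(\Phi'(y^*)-\Phi'(y))J$, and the supremum norm is submultiplicative. Therefore
$$\|\Psi(0)\|\leq c_2\varepsilon,\qquad\|\Psi'(g)\|\leq c_2(\|g\|+\varepsilon)\quad\text{for }\|g\|\leq1.$$
Choose $\rho\in(0,1]$ with $c_2\rho\leq1/4$ and $c_1\rho<\min_{|w|=1}Q(w)$. Then choose $\varepsilon\in(0,\rho]$ with $c_2\varepsilon\leq\rho/2$. On the ball $\|g\|\leq\rho$ the map $\Psi$ has Lipschitz constant at most $1/2$, and it maps this ball into itself. Its fixed point gives $y\in Z$ with
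$$y_1^n+\cdots+y_n^n=u\,y_0^n,\qquad y_0>0\ \text{on }\RR.$$
Multiply by $|h|^{n\nu}$ and take $p_i=|h|^\nu y_i$ and $q=|h|^{\nu-1}y_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sub3}

Let $\deg D=2e$. If $e=0$, then $f$ is a positive constant and there is nothing to prove. So let $e>0$.

\medskip
\noindent\textbf{Case 1.} $R=\RR$: Let $\varepsilon=\varepsilon(n,e)$. Approximating $t^{-1/n}$ by the Weierstrass theorem, we find $\varphi\in\RR[t]$ such that
$$\varphi(t)>0\quad\text{and}\quad|t\varphi(t)^n-1|\leq\varepsilon\qquad(c\leq t\leq1).$$
Its degree $N$ depends only on $n$, $c$ and $e$. Put
$$u=f/D^s,\qquad q_0=D^{sN}\varphi(u),\qquad F=q_0^nf,\qquad\widetilde D=D^{1+nN}.$$
Then $q_0$ is a positive polynomial and $F/\widetilde D^s=u\varphi(u)^n$ differs from $1$ by at most $\varepsilon$. The polynomial $\widetilde D$ has the same roots as $D$, so at most $e$ distinct ones in the upper half-plane. Proposition \ref{near} gives
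$$(qq_0)^nf=p_1^n+\cdots+p_n^n$$
with $qq_0$ positive. The degrees of the $p_i$, and hence that of $qq_0$, are at most $B:=\nu e(1+nN)$.

\medskip
\noindent\textbf{Case 2.} $R$ is arbitrary: For fixed $n$, $c$ and $e$ the hypothesis forces $\deg f=ne$. So the assertion of the theorem, with the degree bound $B$, is a first-order sentence in the language of ordered fields. It holds in $\RR$ by Case 1, and therefore in $R$ by Tarski's transfer principle.\qed

\subsection{The upper bound for $p_n(R(x))$}

The comparison of $\sum f_i^{2s}$ with $(\sum f_i^2)^s$ in the next proof goes back to \cite{Bec82}.

\begin{corollary}\label{upper}
For every real closed field $R$ we have $p_n(R(x))\leq n$.
\end{corollary}

\begin{proof}
Let $f=f_1^n+\cdots+f_r^n\neq0$ with $f_i\in R(x)$ and $r\geq2$. After multiplying $f$ by a nonzero $n$--th power we may assume that the $f_i$ are polynomials without a common factor. Then $D=f_1^2+\cdots+f_r^2$ is positive and $r^{1-s}D^s\leq f\leq D^s$ on $R$. Apply Theorem \ref{main}.
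\end{proof}

Over $\RR$ we obtain the following form of Becker's criterion. The equivalence of the first two statements is from \cite{Bec82}.

\begin{corollary}
For a nonzero $f\in\RR[x]$ the following statements are equivalent:
\begin{enumerate}[(1)]
\item $f$ is a sum of $n$--th powers in $\RR(x)$.
\item $f\geq0$ on $\RR$, and $n$ divides $\deg f$ and the multiplicity of every real root of $f$.
\item $q^nf=p_1^n+\cdots+p_n^n$ for some $p_1,\ldots,p_n,q\in\RR[x]$ with $q$ positive.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication $(3)\Rightarrow(1)$ is clear. The implication $(1)\Rightarrow(2)$ holds because leading terms of even powers cannot cancel at a real point or at infinity. If (2) holds, then $f=g^nf_1$ with $f_1$ positive of degree $nd$ for some $d$. The quotient $f_1/(1+x^2)^{sd}$ lies between two positive constants. So Theorem \ref{main} applies to $f_1$, with $D$ a constant multiple of $(1+x^2)^d$, and gives (3).
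\end{proof}

\section{Sums of three powers and the value of $p_4(\RR(x))$}\label{S4}

In this section we show that a generic polynomial of degree $3n$ is not a sum of three $n$--th powers (see Theorem \ref{lower}), and then determine $p_4(\RR(x))$ (see Corollary \ref{four}). We write $C=R(\sqrt{-1})$.

\begin{theorem}\label{lower}
Let $R$ be a real closed field and let $f\in R[x]$ have degree $3n$. Assume that its roots $\alpha_1,\ldots,\alpha_{3n}\in C$ are algebraically independent over $\QQ$. Then $f$ is not a sum of three $n$--th powers in $R(x)$.
\end{theorem}

\begin{remark}
Since the degree of a denominator is not bounded, counting coefficients does not suffice. We use a Wronskian, as is usual in Waring's problem for polynomials \cite{NS79}. For $n=4$ this is an algebraic form of the standard bound on the dimension of a family of curves on a K3 surface.
\end{remark}

\begin{proof}[Proof of Theorem \ref{lower}]
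Assume on the contrary that
\begin{equation}\label{three}
S:=p_1^n+p_2^n+p_3^n=fq^n,\qquad p_1,p_2,p_3,q\in R[x],\quad q\neq0.
\end{equation}
Since $f$ is squarefree, a common factor of the $p_i$ divides $q$, so we may assume there is none. Let $d=\max\deg p_i$. Leading terms do not cancel, hence $\deg S=nd$, $\deg q=d-3$ and $d\geq3$. The vector $p=(p_1,p_2,p_3)$ defines a nonconstant map $\PP^1\to\PP^2$. Let $\Gamma$ be its image.

\medskip
\noindent\textbf{Claim 1.} The map $p\colon\PP^1\to\Gamma$ is birational.
\medskip

By L\"uroth's theorem, $p=\widetilde p\circ g$, where $g\in R(x)$ has degree $k$ and $\widetilde p$ is a birational parametrization of $\Gamma$ by three binary forms over $R$ without a common factor. Suppose that $k\geq2$.

The form $\widetilde S=\widetilde p_1^{\,n}+\widetilde p_2^{\,n}+\widetilde p_3^{\,n}$ has degree divisible by $n$ and no zero in $\PP^1(R)$. Let $m_\beta$ be its order of vanishing at $\beta\in\PP^1(C)$, and let $e_\xi$ be the ramification index of $g$ at $\xi$. The order of $S$, viewed as a form of degree $nd$, at $\xi$ is $e_\xi m_{g(\xi)}$. So \eqref{three} gives
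\begin{equation}\label{cong}
e_\xi m_{g(\xi)}\equiv
\begin{cases}1\pmod n,&\text{if }\xi\in\{\alpha_1,\ldots,\alpha_{3n}\},\\0\pmod n,&\text{otherwise.}\end{cases}
\end{equation}

Let $Z=\{g(\alpha_1),\ldots,g(\alpha_{3n})\}$ and $z=\Card Z$. The set $Z$ consists of pairs of conjugate nonreal points, so $z$ is even. Put $y=zk-3n$. Since $z\leq3n\leq zk$, we have $0\leq y\leq z(k-1)$. By \eqref{cong}, $m_\beta$ is coprime to $n$ for $\beta\in Z$, and so $n\mid e_\xi$ for every $\xi\in g^{-1}(Z)$ other than the $\alpha_j$. Therefore $\Card g^{-1}(Z)\leq3n+y/n$, and
$$\sum_{\xi\in g^{-1}(Z)}(e_\xi-1)=zk-\Card g^{-1}(Z)\geq\tfrac34y.$$
By the Riemann--Hurwitz formula, the sum of $e_\xi-1$ over all $\xi$ is $2k-2$. Let $B$ be the union of $Z$ and the set of critical values of $g$, and let $b=\Card B$. We show that $4\leq b<3n$.

\medskip
\noindent\textbf{Case 1.} $z\geq4$: Here $4\leq b\leq z+2k-2-\frac34y$, and hence
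$$3n-b\geq(z-2)(k-1)-\tfrac14y\geq\big(\tfrac34z-2\big)(k-1)>0.$$

\noindent\textbf{Case 2.} $Z=\{\beta,\bar\beta\}$: Since $m_\beta=m_{\bar\beta}$ is coprime to $n$ and $n>2$, the sum $m_\beta+m_{\bar\beta}$ is not divisible by $n$. So $\widetilde S$ has another pair of zeros $\beta',\bar\beta'$ whose multiplicity is not divisible by $n$. By \eqref{cong}, every point over these two is ramified. Thus they are critical values, and together they contribute at least $k$ to the Riemann--Hurwitz sum. Using $2k=3n+y$ we get
$$4\leq b\leq4+(2k-2)-\tfrac34y-k=2+\tfrac32n-\tfrac14y<3n.$$

In both cases, move three points of $B$ to $0,1,\infty$ by a M\"obius transformation of the target. Let $K_0\subseteq C$ be the algebraic closure of the field generated by the other $b-3$ points. By Theorem \ref{RET}, some M\"obius transformation maps $g^{-1}(B)$, and in particular all $\alpha_j$, into $\PP^1(K_0)$. So the field $\QQ(\alpha_1,\ldots,\alpha_{3n})$ has transcendence degree at most $(b-3)+3<3n$. This contradiction proves Claim 1.
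\medskip

Since the $\alpha_j$ are algebraically independent, there are derivations $\delta_1,\ldots,\delta_{3n}$ of $C$ with $\delta_j\alpha_j=1$ and $\delta_j\alpha_l=0$ for $l\neq j$. Let $\Delta$ be their span over $C$. We let $\delta\in\Delta$ act on the coefficients of polynomials, denote $d/dx$ by a prime, and put
$$W_\delta=\det\begin{pmatrix}p_1&p_2&p_3\\p_1'&p_2'&p_3'\\\delta p_1&\delta p_2&\delta p_3\end{pmatrix}\in C[x].$$

\noindent\textbf{Claim 2.} The subspace $\Delta_0=\{\delta\in\Delta\colon W_\delta=0\}$ has dimension at least $4$.
\medskip

The matrix above maps the column $(p_1^{n-1},p_2^{n-1},p_3^{n-1})^T$ to $(S,S'/n,\delta S/n)^T$. By \eqref{three}, the entries of the latter are divisible by $q^{n-1}$. By Cramer's rule, $q^{n-1}$ divides $W_\delta p_i^{n-1}$ for each $i$, and hence divides $W_\delta$. The minors $p_ip_j'-p_jp_i'$ have degree at most $2d-2$. Since $n\geq4$ and $d\geq3$, it follows that
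$$\deg\big(W_\delta/q^{n-1}\big)\leq3d-2-(n-1)(d-3)\leq7.$$
So the linear map $\delta\mapsto W_\delta$ has rank at most $8$, and $\dim\Delta_0\geq3n-8\geq4$. This proves Claim 2.
\medskip

Let $K\subseteq C$ be the common kernel of the derivations in $\Delta_0$. It is an algebraically closed field. Let $U$ be the irreducible ternary form defining $\Gamma$, scaled so that one of its coefficients is $1$. From $U(p)=0$ we get $\nabla U(p)\cdot p=\nabla U(p)\cdot p'=0$.

The vectors $p$ and $p'$ are linearly independent over $C(x)$, because the map $p$ is nonconstant. So for $\delta\in\Delta_0$ the vector $\delta p$ lies in their span, and applying $\delta$ to $U(p)=0$ gives $(\delta U)(p)=0$. Thus $\delta U$ is a constant multiple of $U$, and the normalized coefficient shows that $\delta U=0$. Hence $\Gamma$ is defined over $K$.

Since $\Gamma$ has geometric genus $0$, it has a birational parametrization $\widehat p$ by binary forms over $K$ without a common factor. By Claim 1, $p=\widehat p\circ\mu$ for a M\"obius transformation $\mu$ over $C$. Each $\mu(\alpha_j)$ is a zero of the nonzero form $\widehat p_1^{\,n}+\widehat p_2^{\,n}+\widehat p_3^{\,n}$, so it lies in $\PP^1(K)$. Therefore $K(\alpha_1,\ldots,\alpha_{3n})$ has transcendence degree at most $3$ over $K$, and its $K$--derivations with values in $C$ form a space of dimension at most $3$. But $\Delta_0$ embeds into this space, since an element of $\Delta$ is determined by its values on the $\alpha_j$. This contradicts Claim 2.
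\end{proof}

\begin{corollary}\label{four}
Let $R$ be a real closed field of transcendence degree at least $3n$ over $\QQ$. Then
$$4\leq p_n(R(x))\leq n.$$
In particular, $p_4(\RR(x))=4$.
\end{corollary}

\begin{proof}
The upper bound is Corollary \ref{upper}. Choose $t_0,\ldots,t_{3n-1}\in R$ algebraically independent over $\QQ$ and let
$$f=(1+x^2)^{3s}+\frac1{6n}\sum_{j=0}^{3n-1}\frac{x^j}{1+t_j^2}.$$
Since $|x|^j\leq(1+x^2)^{3s}$ for $j\leq3n$, the quotient $f/(1+x^2)^{3s}$ takes values in $[\frac12,\frac32]$. Theorem \ref{main}, with $D=2(1+x^2)^3$ and $c=2^{-s-1}$, shows that $f$ is a sum of $n$--th powers in $R(x)$. The polynomial $f$ is monic of degree $3n$ and its other coefficients are algebraically independent, hence so are its roots. By Theorem \ref{lower}, at least four summands are needed.
\end{proof}

\begin{remark}
For $n\geq6$ we do not know whether the bound $p_n(\RR(x))\leq n$ is attained. Also, the lower bound uses transcendental coefficients. If $R$ has transcendence degree less than $12$, e.g., if $R$ is the field of real algebraic numbers, then \eqref{old} and Corollary \ref{upper} give only $p_4(R(x))\in\{3,4\}$.
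\end{remark}

\end{document}
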